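\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}

\title[Decompositions and factors of lacunary functions]
{Polynomial bounds for decompositions and factors of lacunary functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Throughout, $k$ denotes an algebraically closed field of characteristic $0$.
For a non-constant rational function $f\in k(X)$ we put
$\deg f:=[k(X):k(f)]$. We denote by $\ell(f)$ the least integer $\ell$
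such that $f=P/Q$ with polynomials $P,Q\in k[X]$ which together have $\ell$
terms. We do not require $P$ and $Q$ to be coprime; for instance,
$\ell(1+X+\cdots+X^n)\leq 4$. We call $h\in k(X)$ \emph{special} if
\[
h=\lambda(aX^n+bX^{-n})
\]
for some $\lambda\in k(X)$ of degree $1$, some $n\geq 1$, and some
$a,b\in k$ not both zero.

Fuchs and Zannier \cite{FZ} studied the decompositions
\begin{equation}\label{1.1}
f=g\circ h\quad\mbox{with $g,h\in k(X)$ non-constant and $h$ not special,}
\end{equation}
and showed that each of them satisfies
\begin{equation}\label{1.2}
\deg g\leq 2016\cdot 5^{\ell(f)}.
\end{equation}
The special functions have to be excluded, because $X^{Dn}+c^DX^{-Dn}$ is a
polynomial of degree $D$ in $X^n+cX^{-n}$. When $f,g,h$ are polynomials,
Zannier \cite{Z} had earlier obtained a bound which is quadratic in the
number of terms of $f$. This leaves the problem whether for rational
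functions, too, $\deg g$ is bounded by a polynomial in $\ell(f)$.
As far as we know, \eqref{1.2} has not been improved. Our main result solves
this problem.

\begin{theorem}\label{T1}
Every decomposition \eqref{1.1} satisfies
\[
\deg g<\tfrac14\,\ell(f)^4 .
\]
\end{theorem}

The example $g=X^D$, $h=X+X^2$, in which $\ell(f)\leq D+2$, shows that any
such bound has to grow at least linearly. We do not know the best exponent.
For the inner function $h$, Fuchs, Mantova and Zannier \cite{FMZ} proved
that $\ell(h)$ is bounded in terms of $\ell(f)$; we do not deal with that
question here.

Denote by $q^{\circ n}$ the $n$-th iterate of a rational function $q$.
For $q$ of degree at least $3$ outside some exceptional families, Fuchs and
Zannier deduced from \eqref{1.2} a lower bound for $\ell(q^{\circ n})$ which
is linear in $n$. Theorem \ref{T1} gives exponential growth, for every $q$ of
degree at least $2$ other than a monomial.

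\begin{corollary}
Let $q\in k(X)$ have degree $d\geq 2$, and assume that $q$ is not of the
shape $cX^{d}$ or $cX^{-d}$. Then
\[
\ell(q^{\circ n})>d^{\,n/4-1}\quad\mbox{for all $n\geq 1$.}
\]
\end{corollary}

This should be compared with the trivial upper bound
$\ell(q^{\circ n})\leq 2d^n+2$.

Our method applies also to the factorization of polynomials with few terms.
By a \emph{binomial} we mean a Laurent polynomial with exactly two terms.
For a non-zero $F\in k[X_1^{\pm1},\ldots,X_n^{\pm1}]$, let $N(F)$ be the
number of irreducible factors of $F$ which are not binomials, counted with
multiplicity. The number of binomial factors cannot be bounded in terms of
the number of terms, as $X_1^D-1$ shows.

\begin{theorem}\label{T2}
Let $n\geq 1$, and let $F\in k[X_1^{\pm1},\ldots,X_n^{\pm1}]$ have
$t\geq 1$ terms. Then
\begin{equation}\label{1.3}
N(F)\leq \tfrac43\,(t-1)(t-2).
\end{equation}
\end{theorem}

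For every $t\geq 3$ there is a polynomial in two variables with $t$ terms and
$N(F)=2t-5$; see the end of Section 4.

For polynomials $F$ with algebraic coefficients, Avenda\~no, Krick and Sombra
\cite{AKS} obtained
\[
N(F)\leq 10^{14}\,n^8\,h_1(F)\,\log^5\big(\max\{16,\,n\deg F\}\big),
\]
where $h_1(F)$ is a logarithmic height of $F$. The bound \eqref{1.3} is
independent of the height, the degree and the number of variables.
Amoroso and Sombra \cite{AS} described the factorizations in certain families
of bivariate polynomials with fixed coefficients and varying exponents. They
proposed a conjecture for general families of this kind, which would imply
that $N(F)$ is bounded in each family. Theorem \ref{T2} gives this consequence
unconditionally, and uniformly in the coefficients. In \cite{AKS} it is asked
whether a polynomial in $\Q[X]$ with $t$ terms has at most $t^{O(1)}$
non-cyclotomic irreducible factors. Theorem \ref{T2} is a geometric
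counterpart of this statement, but says nothing about the question over $\Q$.

Both theorems follow from a gap principle, the Proposition in Section 2.
It implies that if the exponents of one variable in a polynomial $F$ have a
long gap, then a non-binomial irreducible factor $G$ of $F$ divides the parts
of $F$ on both sides of the gap. Gap principles depending on heights go back
to Cucker, Koiran and Smale \cite{CKS} and Lenstra \cite{L}; see also
\cite{AKS}. Versions independent of the coefficients were proved with
Wronskians by Chattopadhyay, Grenet, Koiran, Portier and Strozecki
\cite{CGKPS} and by Grenet \cite{G}. What is new in our version is that the
required gap is \emph{linear} in the degree of $G$ in the chosen variable, and
independent of its degree in the other variable. This allows us to use it for
factors of arbitrarily large degree. We obtain it by combining the inequality
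of Brownawell and Masser \cite{BM} and Voloch \cite{V} with an estimate for
the area of the Newton polygon of $G$. The idea of applying that inequality on
a component of the curve $h(X)=h(Y)$ is due to Zannier \cite{Z}, and is also
the starting point of \cite{FZ}.

The gap principle is established in Section 2, and Theorem \ref{T1} is derived
from it in Section 3. Theorem \ref{T2} is proved for two variables in
Section 4 and for any number of variables in Section 5. Section 6 contains
the proof of the Corollary.

\section{Results for plane curves}

Put $R:=k[X^{\pm1},Y^{\pm1}]$. This is a unique factorization domain whose
units are the non-zero scalar multiples of monomials. For a non-zero
$F=\sum c_{ij}X^iY^j\in R$, let $\supp F$ be the set of $(i,j)\in\Z^2$ with
$c_{ij}\neq 0$, and let $\Delta(F)$ be its convex hull, the Newton polygon of
$F$. Let $w(F)$ be the difference between the largest and the smallest
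exponent of $X$ in $F$. We have
\begin{equation}\label{2.1}
\Delta(F_1F_2)=\Delta(F_1)+\Delta(F_2),\qquad w(F_1F_2)=w(F_1)+w(F_2).
\end{equation}
For $s\in\R$ we define the truncation
\[
F_{<s}:=\sum_{i<s}c_{ij}X^iY^j .
\]
By a \emph{monomial change of variables} we mean the automorphism of $R$
given by an element of ${\rm GL}_2(\Z)$, and similarly for more variables.

In this section we fix an irreducible $G\in R$ which is not a binomial.
Then $\supp G$ does not lie on a line. For otherwise, after a monomial change
of variables, $G$ would be a unit times an irreducible polynomial in one
variable, hence a binomial. So $\Delta(G)$ has positive area, and $w(G)>0$.

Let $L$ be the quotient field of $R/(G)$, and let $x,y\in L^*$ be the images
of $X,Y$. Thus, $F\in R$ is divisible by $G$ if and only if $F(x,y)=0$.
We identify the places of $L/k$ with discrete valuations $v$ having value
group $\Z$. For $u\in L^*$ let $\deg_L u$ be the number of poles of $u$,
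counted with multiplicity; this equals $[L:k(u)]$ if $u\notin k$. Let $S$ be
the set of places at which $x$ or $y$ has a zero or a pole, let $\gamma$ be
the genus of $L$, and put
\[
\chi:=2\gamma-2+|S| .
\]

Our first lemma is the inequality from \cite{BM}, \cite{V}. We include its
short proof.

\begin{lemma}\label{L1}
Let $u_1,\ldots,u_m\in L^*$ $(m\geq 2)$ have no zeros or poles outside $S$.
Assume that they are linearly dependent over $k$, but that any $m-1$ of them
are linearly independent. Then
\[
\deg_L(u_i/u_j)\leq \binom{m-1}{2}\chi\quad\mbox{for all $i,j$.}
\]
\end{lemma}

\begin{proof}
Put $\beta:=\binom{m-1}{2}=0+1+\cdots+(m-2)$. For $z\in L\setminus k$ and
$1\leq i\leq m$, consider the Wronskian
\[
W_{z,i}:=\det\Big(\frac{d^ru_j}{dz^r}\Big)_{0\leq r\leq m-2,\ j\neq i}.
\]
It is non-zero, since the $u_j$ $(j\neq i)$ are linearly independent over
$k$. All coefficients in the linear relation between $u_1,\ldots,u_m$ are
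non-zero, so $W_{z,i}/W_{z,1}\in k^*$. By the chain rule,
$W_{z,i}=(dz/d\pi)^{-\beta}W_{\pi,i}$ for any $\pi\in L\setminus k$.

Fix $z$ and put $\varphi:=W_{z,1}/(u_1\cdots u_m)$. Let $v$ be a place with
local parameter $\pi$, and choose $i$ such that $v(u_i)$ is minimal. The
function $u_j^{-1}\,d^ru_j/d\pi^r$ has valuation at least $-r$ if $v\in S$,
and at least $0$ if $v\notin S$. So $W_{\pi,i}/\prod_{j\neq i}u_j$ has
valuation at least $-\beta\varepsilon_v$, where $\varepsilon_v=1$ for
$v\in S$ and $\varepsilon_v=0$ otherwise. Hence
\[
v(\varphi)\geq-\min_j v(u_j)-\beta\,v(dz/d\pi)-\beta\varepsilon_v .
\]
We sum over all places. Since $\sum_v v(\varphi)=0$ and the divisor of $dz$
has degree $2\gamma-2$, we get $-\sum_v\min_jv(u_j)\leq\beta\chi$. The lemma
follows, because $\deg_L(u_i/u_j)=-\sum_v\min\{v(u_i),v(u_j)\}$.
\end{proof}

The next lemma shows that a monomial with a large exponent of $x$ can have
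small degree only if $\chi$ is correspondingly small.

\begin{lemma}\label{L2}
Let $(a,b)\in\Z^2$ be non-zero. Then $x^ay^b\notin k$, and
\[
|a|\cdot\chi\leq 2\,w(G)\cdot\deg_L(x^ay^b).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{2.2}
\chi\leq 2\area\Delta(G).
\end{equation}
Let $I$ and $B$ be the numbers of lattice points in the interior and on the
boundary of $\Delta(G)$. Baker's theorem (see \cite{B}) states that the
geometric genus of an irreducible plane curve is at most the number of
interior lattice points of its Newton polygon. So $\gamma\leq I$. By Pick's
formula, $2\area\Delta(G)=2I-2+B$. Thus it suffices to check that
$|S|\leq B$.

Let $v\in S$. Since $G(x,y)=0$, the non-zero linear form
$(i,j)\mapsto iv(x)+jv(y)$ attains its minimum on $\supp G$ at least twice.
Hence $(v(x),v(y))$ is an inner normal vector of an edge of $\Delta(G)$.
Consider the places belonging in this way to a given edge, and suppose that
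this edge contains $e+1$ lattice points. After a monomial change of variables
and multiplication by a unit, we may assume that $G$ is an irreducible
polynomial in $k[X,Y]$ and that the edge lies on the line $j=0$. The places in
question then have $v(x)=0$, $v(y)>0$. They are branches of the affine curve
$G=0$ at points $(\xi,0)$ with $\xi\in k^*$. The number of branches at such a
point is at most the multiplicity of $\xi$ as a root of $G(X,0)$, and these
multiplicities add up to $e$. Summing over the edges we obtain $|S|\leq B$,
and hence \eqref{2.2}.

Let $\delta>0$ be the length of the image of $\Delta(G)$ under the linear
form $(i,j)\mapsto aj-bi$. We claim that
\begin{equation}\label{2.3}
\deg_L(x^ay^b)=\delta .
\end{equation}
By homogeneity we may assume that $\gcd(a,b)=1$. Choose $c,d\in\Z$ with
$ad-bc=1$, and put $X':=X^aY^b$, $Y':=X^cY^d$. When $X^iY^j$ is written as a
monomial in $X',Y'$, the exponent of $Y'$ is $aj-bi$. So $G$ is a unit times
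an irreducible polynomial in $k[X',Y']$ of degree $\delta$ in $Y'$. It follows
that $x^ay^b$ is transcendental over $k$ and that $[L:k(x^ay^b)]=\delta$.
This proves \eqref{2.3}.

For $a=0$ the inequality of the lemma is trivial. For $a\neq 0$, the linear
map $(i,j)\mapsto(i,\,aj-bi)$ has determinant $a$, and it maps $\Delta(G)$
into a rectangle with sides $w(G)$ and $\delta$. Therefore
$|a|\area\Delta(G)\leq w(G)\,\delta$. We conclude by \eqref{2.2} and
\eqref{2.3}.
\end{proof}

For $F\in R$ and $A\subset\Z^2$, we denote by $F_A$ the sum of those terms of
$F$ whose exponent vectors lie in $A$.

\begin{lemma}\label{L3}
Every finite, non-empty set $A\subset\Z^2$ has a partition into non-empty
sets $A_1,\ldots,A_r$ with the following properties.

{\rm (i)} If $F\in R$ has its support in $A$ and is divisible by $G$, then
$F_{A_1},\ldots,F_{A_r}$ are divisible by $G$.

{\rm (ii)} The first coordinates of any two points of $A_i$ differ by at most
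\[
(|A_i|-1)(|A_i|-2)\,w(G).
\]
\end{lemma}

\begin{proof}
Call $C\subset A$ a \emph{circuit} if the functions $x^ay^b$ $((a,b)\in C)$
are linearly dependent over $k$, and $C$ is minimal with this property.
Call two points of $A$ equivalent if they are equal or lie in a common
circuit. For any finite family of vectors this is an equivalence relation;
its classes are the connected components of the associated matroid
\cite[Section 4.1]{O}. Let $A_1,\ldots,A_r$ be the classes.

The support of a non-zero multiple $F$ of $G$ with $\supp F\subset A$
contains a circuit $C$. By subtracting from $F$ a suitable multiple of $G$
with support $C$, we can make the support smaller. By induction, $F$ is a sum
of multiples of $G$ each of which has a circuit as its support. Every circuit
lies in a single class, and (i) follows.

Now take two distinct points of $A_i$, with difference $(a,b)$. They lie in a
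circuit $C\subset A_i$, say of cardinality $m$. By Lemmas \ref{L2} and
\ref{L1},
\[
0<\deg_L(x^ay^b)\leq\binom{m-1}{2}\chi .
\]
In particular, $\chi>0$ and $m\geq 3$. Using Lemma \ref{L2} once more, we find
\[
|a|\,\chi\leq 2\,w(G)\deg_L(x^ay^b)\leq (m-1)(m-2)\,w(G)\,\chi .
\]
We divide by $\chi$ and use $m\leq|A_i|$ to obtain (ii).
\end{proof}

The proof shows that circuits have at least three elements. So every non-zero
multiple of $G$ has at least three terms.

\begin{proposition}
Let $\mu\geq 1$, and let $F\in R$ be a non-zero multiple of $G^\mu$ with at
most $t$ terms. Then the set
\[
E:=\{s\in\R:\ \mbox{$G^\mu$ does not divide $F_{<s}$}\}
\]
is a finite union of intervals, of total length at most $(t-1)(t-2)\,w(G)$.
\end{proposition}

\begin{proof}
The first assertion is clear, since $F_{<s}$ changes at only finitely many
values of $s$.

As in \cite{L}, we handle the multiplicity by differentiation. Put
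$\theta:=X\,\partial/\partial X$. If $a$ is the smallest exponent of $X$ in
$G$, then $\theta G-aG$ is non-zero and $w(\theta G-aG)<w(G)$. So by
\eqref{2.1}, $G$ does not divide $\theta G$. If $e\geq 1$ and $G$ does not
divide $U\in R$, then
\[
\theta(G^eU)=G^{e-1}(eU\,\theta G+G\,\theta U)
\]
is therefore divisible by $G^{e-1}$ but not by $G^e$. Hence for every
$F'\in R$,
\begin{equation}\label{2.4}
G^\mu\mid F'\quad\Longleftrightarrow\quad
G\mid\theta^jF'\ \mbox{ for $j=0,\ldots,\mu-1$.}
\end{equation}

Apply Lemma \ref{L3} to $A:=\supp F$. Let $J_i$ be the smallest closed
interval containing the first coordinates of the points of $A_i$. Suppose that
$s\notin J_1\cup\cdots\cup J_r$, and let $0\leq j<\mu$. Then $\theta^jF$ has
its support in $A$, and is divisible by $G$. Further,
$\theta^j(F_{<s})=(\theta^jF)_{<s}$ is the sum of some of the
$(\theta^jF)_{A_i}$. By Lemma \ref{L3}(i) it is divisible by $G$. So
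$s\notin E$, by \eqref{2.4}.

Thus $E\subset J_1\cup\cdots\cup J_r$. By Lemma \ref{L3}(ii), the sum of the
lengths of the $J_i$ is at most
\[
w(G)\sum_{i=1}^r(|A_i|-1)(|A_i|-2)\leq w(G)\,(t-2)\sum_{i=1}^r(|A_i|-1)
\leq (t-1)(t-2)\,w(G).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T1}}

We first apply the Proposition to curves with separated variables.

\begin{lemma}\label{L4}
Let $G,L,x,y$ be as in Section 2, and let $f_1,f_2\in k(X)$ be non-constant
rational functions with $f_1(x)=f_2(y)$. For $i=1,2$ write $f_i=P_i/Q_i$,
where $P_i,Q_i\in k[X]$ have $p_i,q_i$ terms, respectively, and
$p_i+q_i=\ell(f_i)$. Then
\[
\deg f_1<(p_1q_2+q_1p_2)^2\,w(G).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L2}, $x$ and $y$ are transcendental over $k$, so $f_1(x)$ and
$f_2(y)$ are defined. The polynomial
\[
F:=P_1(X)Q_2(Y)-Q_1(X)P_2(Y)
\]
has at most $t:=p_1q_2+q_1p_2$ terms. It is non-zero since $f_1$ is
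non-constant, and it is divisible by $G$ since $F(x,y)=0$.

Let $a_0$ and $a_1$ be the smallest and the largest exponent occurring in
$P_1$ or $Q_1$. Then $\deg f_1\leq a_1-a_0$. We show that $G$ does not divide
$F_{<s}$ for any $s$ with $a_0<s<a_1$. For such $s$ we have
\[
F_{<s}=P^*(X)Q_2(Y)-Q^*(X)P_2(Y),
\]
where $P^*,Q^*$ consist of the terms of $P_1,Q_1$ of degree less than $s$.
The polynomials $P^*,Q^*$ are not both zero, and together they have fewer
than $\ell(f_1)$ terms. If $G$ divided $F_{<s}$, we would have
\[
P^*(x)=Q^*(x)f_2(y)=Q^*(x)f_1(x),
\]
and so $P^*=Q^*f_1$, because $x$ is transcendental. Then $Q^*\neq 0$ and
$f_1=P^*/Q^*$, contrary to the definition of $\ell(f_1)$.

The Proposition with $\mu=1$ now gives
$a_1-a_0\leq(t-1)(t-2)\,w(G)<t^2\,w(G)$.
\end{proof}

Let $\mathcal{D}$ be the group of $k$-automorphisms of $k(X)$ of the shape
$X\mapsto cX$ or $X\mapsto c/X$ with $c\in k^*$. The role of the special
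functions is explained by the following lemma; compare \cite{FZ}.

\begin{lemma}\label{L5}
Let $h=h_1/h_2$ be non-constant, with $h_1,h_2\in k[X]$ coprime.

{\rm (i)} The function $h$ is special if and only if $k(h)$ is the fixed field
of a finite subgroup of $\mathcal{D}$.

{\rm (ii)} If $h$ is not special, then
\[
H:=h_1(X)h_2(Y)-h_2(X)h_1(Y)
\]
has an irreducible factor in $R$ which is not a binomial.
\end{lemma}

\begin{proof}
(i) Let $\Gamma$ be a finite subgroup of $\mathcal{D}$. Its elements of the
shape $X\mapsto cX$ are the maps $X\mapsto\zeta X$ with $\zeta^n=1$, for some
$n\geq 1$. If $\Gamma$ has no other elements, its fixed field is $k(X^n)$.
Otherwise $\Gamma$ has order $2n$ and contains a map $X\mapsto c/X$. Then the
function $X^n+c^nX^{-n}$ is invariant and has degree $2n$, so it generates the
fixed field. All $n\geq 1$ and $c\in k^*$ occur in this way. The generators of
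these fields are precisely the special functions.

(ii) Assume that all irreducible factors of $H$ are binomials. Let $\eta$ be a
conjugate of $X$ over $k(h)$ in an algebraic closure of $k(X)$. Then $\eta$ is
transcendental over $k$, and $h(\eta)=h(X)$. So $(X,\eta)$ is a zero of an
irreducible factor of $H$, which gives $X^a\eta^b\in k^*$ for some non-zero
$(a,b)\in\Z^2$. Put $M:=k(X,\eta)$. From $h(X)=h(\eta)$ we get
$\deg_MX=\deg_M\eta$, while $|a|\deg_MX=|b|\deg_M\eta$. Hence $|a|=|b|\neq 0$,
and so $\eta=cX$ or $\eta=c/X$ with $c\in k^*$. It follows that $k(X)/k(h)$ is
a Galois extension whose group is contained in $\mathcal{D}$. By (i), $h$ is
special.
\end{proof}

Now consider a decomposition \eqref{1.1}. By Lemma \ref{L5}, the polynomial
$H$ has an irreducible factor $G\in R$ which is not a binomial. By
\eqref{2.1} we have $w(G)\leq w(H)\leq\deg h$. In the function field $L$ of $G$
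we have $h(x)=h(y)$, and therefore $f(x)=f(y)$.

Write $f=P/Q$, where $P,Q$ have $p,q$ terms and $p+q=\ell(f)$. Then
$2pq\leq\frac12\ell(f)^2$. Lemma \ref{L4} with $f_1=f_2=f$ yields
\[
\deg g\cdot\deg h=\deg f<(2pq)^2\,w(G)\leq\tfrac14\,\ell(f)^4\cdot\deg h .
\]
Dividing by $\deg h$ we obtain Theorem \ref{T1}. \qed

\section{Proof of Theorem \ref{T2} for two variables}

We use induction on $t$. Let $F\in R$ have $t$ terms. If $N(F)=0$, which is
always the case for $t\leq 2$, then \eqref{1.3} holds. So assume that $t\geq3$
and $N(F)>0$.

Let $G_1,\ldots,G_r$ be the pairwise non-associated irreducible factors of $F$
which are not binomials, and let $\mu_1,\ldots,\mu_r$ be their multiplicities.
By \eqref{2.1},
\begin{equation}\label{4.1}
0<\sum_{i=1}^r\mu_i\,w(G_i)\leq w(F).
\end{equation}
Let $J$ be the open interval, of length $w(F)$, between the smallest and the
largest exponent of $X$ in $F$. For $s\in J$, let $\nu(s)$ be the sum of the
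$\mu_i$ over those $i$ for which $G_i^{\mu_i}$ does not divide $F_{<s}$. The
Proposition and \eqref{4.1} give
\[
\int_J\nu(s)\,ds\leq(t-1)(t-2)\sum_{i=1}^r\mu_i\,w(G_i)\leq(t-1)(t-2)\,w(F).
\]
Hence we can choose $s\in J$ with $\nu(s)\leq(t-1)(t-2)$.

Both $F_{<s}$ and $F-F_{<s}$ are non-zero. One of them, say $F'$, has $t'$
terms with $1\leq t'\leq t/2$. Every $G_i^{\mu_i}$ which divides $F_{<s}$ also
divides $F-F_{<s}$, and so it divides $F'$. Therefore
$N(F)\leq\nu(s)+N(F')$. Since $(t'-1)(t'-2)\leq\frac14(t-1)(t-2)$, the
induction hypothesis leads to
\[
N(F)\leq(t-1)(t-2)+\tfrac43\,(t'-1)(t'-2)\leq\tfrac43\,(t-1)(t-2).
\]
This is \eqref{1.3}. \qed

\medskip

We now give the example announced in the Introduction, which is a classical
circulant determinant. Let $t\geq 3$ and $m:=2t-5$, and put
\[
F:=\prod_{\zeta^m=1}(1-\zeta X-\zeta^{-1}Y).
\]
Clearly, $N(F)=m$. Define $\alpha,\beta$ by $\alpha+\beta=1$,
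$\alpha\beta=XY$. The factor belonging to $\zeta$ equals
$-(\zeta X-\alpha)(\zeta X-\beta)/(\zeta X)$. Since $m$ is odd, it follows that
\[
F=-(X^m-\alpha^m)(X^m-\beta^m)/X^m=\alpha^m+\beta^m-X^m-Y^m .
\]
By Waring's formula,
\[
\alpha^m+\beta^m=\sum_{i=0}^{(m-1)/2}\frac{m}{m-i}\binom{m-i}{i}(-XY)^i .
\]
So $F$ has exactly $(m+1)/2+2=t$ terms.

\section{Proof of Theorem \ref{T2} in the general case}

For $n=1$ we have $N(F)=0$. Let $n\geq 3$. We reduce to the case of two
variables by moving the other variables into the field of constants.

Let $G_1,\ldots,G_N$, where $N=N(F)$, be the irreducible factors of $F$ which
are not binomials, repeated according to multiplicity. We may assume that
$N>0$. As in Section 2, the support of $G_i$ does not lie on a line. So among
the differences of its points there are two linearly independent vectors
${\bf v}_i,{\bf v}_i'\in\Z^n$. Choose linear forms $l_1,l_2:\Z^n\to\Z$ such that
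\begin{equation}\label{5.1}
l_1({\bf v}_i)\,l_2({\bf v}_i')-l_1({\bf v}_i')\,l_2({\bf v}_i)\neq 0
\quad\mbox{for $i=1,\ldots,N$.}
\end{equation}
This is possible, since each left-hand side is a non-zero polynomial in the
coefficients of $l_1,l_2$. Condition \eqref{5.1} is preserved if we replace
$l_1,l_2$ by a basis of the group of all integral linear forms in
$\Q l_1+\Q l_2$. Such a basis extends to a basis of ${\rm Hom}(\Z^n,\Z)$. So
after a monomial change of variables, which affects neither $t$ nor $N$, we may
assume that $l_1,l_2$ are the first two coordinates.

Put $K:=k(X_3,\ldots,X_n)$, and let $\overline K$ be an algebraic closure of
$K$. We view $F$ and the $G_i$ as elements of $K[X_1^{\pm1},X_2^{\pm1}]$. By
\eqref{5.1}, the Newton polygon of $G_i$ has positive area. In particular,
$G_i$ is not a unit of this ring. The ring is a localization of
$k[X_1^{\pm1},\ldots,X_n^{\pm1}]$, so $G_i$ is irreducible in it.

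Hence the irreducible factors of $G_i$ in
$\overline K[X_1^{\pm1},X_2^{\pm1}]$ are, up to units, conjugate over $K$.
Their Newton polygons are therefore translates of one another. By \eqref{2.1},
these polygons cannot be segments. So each $G_i$ has an irreducible factor over
$\overline K$ which is not a binomial.

Since $G_1\cdots G_N$ divides $F$, the element $F$ of
$\overline K[X_1^{\pm1},X_2^{\pm1}]$ has at least $N$ non-binomial irreducible
factors, counted with multiplicity. It has at most $t$ terms. The result of
Section 4, with $\overline K$ in place of $k$, gives
$N\leq\frac43(t-1)(t-2)$. \qed

\section{Proof of the Corollary}

For a non-constant $q\in k(X)$ and $z\in k\cup\{\infty\}$, denote by $e_q(z)$
the ramification index of $q$ at $z$. We first prove the following assertion:
\begin{equation}\label{6.1}
\mbox{if $\deg q=d\geq 3$ and $q\circ q$ is special, then $q=cX^{\pm d}$ with
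$c\in k^*$.}
\end{equation}
A special function of degree $D$ has ramification index at least $D/2$ at $0$
and at $\infty$. So
\begin{equation}\label{6.2}
e_q(z)\cdot e_q(q(z))\geq d^2/2\quad\mbox{for $z=0,\infty$.}
\end{equation}
Since $k(q\circ q)\subset k(q)\subset k(X)$, Lemma \ref{L5}(i) and Galois
theory show that $q$ itself is special. Thus there is $\lambda$ of degree $1$
such that either $q=\lambda(X^d)$, or $q=\lambda(X^m+cX^{-m})$ with $c\in k^*$
and $d=2m\geq 4$. In the second case all ramification indices of $q$ are at
most $\max\{m,2\}=d/2$, contradicting \eqref{6.2}. In the first case $e_q$
equals $d$ at $0,\infty$ and $1$ elsewhere. As $d<d^2/2$, inequality
\eqref{6.2} forces $q(0),q(\infty)\in\{0,\infty\}$. So $\lambda$ permutes
$0$ and $\infty$, and \eqref{6.1} follows.

Now let $q$ be as in the Corollary, and suppose that $q^{\circ 4}$ is special.
We apply \eqref{6.1} to $q\circ q$, which has degree $d^2\geq 4$, and find that
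$q\circ q=cX^{\pm d^2}$. Then $e_q=d$ at each of the points
$0,\infty,q(0),q(\infty)$, and $q(0)\neq q(\infty)$. By the Riemann--Hurwitz
formula there are at most two points with $e_q=d$. Hence $q$ permutes $0$ and
$\infty$ and is totally ramified at both. This means that $q=c'X^{\pm d}$ with
$c'\in k^*$, which we have excluded.

So $q^{\circ4}$ is not special. For $n\geq 4$, Theorem \ref{T1} with
$g=q^{\circ(n-4)}$ and $h=q^{\circ 4}$ gives
$d^{\,n-4}<\frac14\ell(q^{\circ n})^4$, whence $\ell(q^{\circ n})>d^{\,n/4-1}$.
For $n<4$ this inequality is trivial. \qed

\end{document}
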